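\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\hH}{\widehat H}
\newcommand{\tW}{\widetilde W}
\newcommand{\tP}{\widetilde P}

\begin{document}

\begin{center}
{\Large\bf Strong Approximation of the PNG Droplet\\[2mm] by the Airy Process}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
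\end{center}

\begin{abstract}
Pr\"ahofer and Spohn proved that the rescaled PNG droplet converges to the Airy process $A(y)$ minus a parabola. We determine the speed of this convergence and the range on which it is uniform. The height $h(x,t)$ can be coupled to $A$ so that, with probability tending to one, it differs from $2\sqrt{t^2-x^2}+t^{1/3}A(t^{-2/3}x)$ by at most $C\log t$ for all $|x|\le t^{5/6}$. No coupling achieves $o(\log t)$. On a bounded window the L\'evy--Prokhorov distance to the limit is of exact order $t^{-1/3}\log t$, and the limit theorem holds uniformly on $|y|\le L_t$ precisely when $L_t=o(t^{1/6})$. The proof uses a determinantal formula for the density of the droplet with respect to a random walk, and a perturbation expansion controlled by operator bounds in fermionic Fock space.
\end{abstract}

\section{The PNG droplet and its scaling limit}

In the polynuclear growth (PNG) model an integer valued profile $h(x,t)$, $x\in\mathbb{R}$, evolves by two rules. Up-steps travel to the left and down-steps to the right at unit speed, and they cancel when they meet. New pairs of steps are created at the points of a space-time Poisson process of intensity $2$. The droplet is obtained by starting from $h=0$ and confining nucleation to $|x|\le t$. Its macroscopic shape is $2\sqrt{t^2-x^2}$, and $h(0,t)$ is the length of the longest increasing subsequence of a Poissonized random permutation, whose limit law was found in \cite{BDJ}. Set
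\begin{equation}
h_t(y)=t^{-1/3}\big(h(yt^{2/3},t)-2t\big).
\end{equation}
The main theorem of Pr\"ahofer and Spohn \cite{PS} is that
\begin{equation}\label{PS}
\lim_{t\to\infty}h_t(y)=A(y)-y^2
\end{equation}
in the sense of finite dimensional distributions, where the Airy process $A$ is stationary and has continuous paths.

The mode of convergence has since been strengthened. Johansson \cite{Joh} proved a functional limit theorem for a discrete version of the model, and Borodin and Olshanski \cite{BO} extended (\ref{PS}) to other space-like cuts. Uniform convergence on compact sets is now known for whole line ensembles \cite{CH,DNV}, and also jointly in space and time \cite{DV}. These theorems concern a fixed window in $y$ and give no error bound. At a single point, on the other hand, there are rates and full asymptotic expansions \cite{FF,BJ,Bor}. We know of no rate for the process, and of no version of (\ref{PS}) on windows growing like a power of $t$.

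Locally the droplet resembles a random walk and the Airy process a Brownian motion. A random walk can be coupled to a Brownian motion with logarithmic error \cite{KMT}. Our main result is that the same accuracy is available for the droplet.

\begin{theorem}\label{main}
There is a constant $C$ such that, for all large $t$ and all $1\le L\le t^{1/6}$, the profile $h(\cdot,t)$ and the Airy process can be realized on one probability space with
\begin{equation}
\IP\Big(\sup_{|x|\le Lt^{2/3}}\big|h(x,t)-2\sqrt{t^2-x^2}-t^{1/3}A(t^{-2/3}x)\big|>C\log t\Big)\le CL\,t^{-1/3}\log t .
\end{equation}
\end{theorem}

The size of the error is optimal, and the range includes every window on which (\ref{PS}) can hold uniformly. To state this, put
\[
d_L=\sup_{|y|\le L}|h_t(y)+y^2-A(y)|.
\]
The L\'evy--Prokhorov distance $\Pi_L(t)$ between the two sides of (\ref{PS}) is the infimum of all $r$ such that $\IP(d_L>r)\le r$ under some coupling.

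\begin{theorem}\label{sharp}
(i) There is $c>0$ such that $\IP(d_1\ge c\,t^{-1/3}\log t)\to1$ as $t\to\infty$, for every choice of couplings. For each fixed $L\ge1$ and all large $t$,
\begin{equation}
c\,t^{-1/3}\log t\le\Pi_L(t)\le CL\,t^{-1/3}\log t .
\end{equation}
(ii) Let $L_t\ge1$. Couplings with $d_{L_t}\to0$ in probability exist if and only if $L_t=o(t^{1/6})$.
\end{theorem}

The droplet is the top line of infinitely many non-touching random walks. Strong approximation of the individual walks is an established tool for such ensembles \cite{DW,DFW}, but its errors add up from line to line. We therefore integrate out all lower lines exactly. This gives the density of the top line as a derivative of a Fredholm determinant. Determinants of this kind, built from hitting probabilities, appear in \cite{CQR,MQR} as the probability of staying below a curve. For the Airy process, the Wiener density was estimated in \cite{Dau} by resampling. The usual trace norm bounds for the determinant deteriorate exponentially with the length of the window. We expand around the true law of the droplet instead, so that every unperturbed stretch of the window contributes a contraction.

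The density is derived in Section 2, and Section 3 collects the estimates needed at the edge. In Section 4 we couple the droplets at times $t$ and $t/8$. Iterating this coupling proves the theorems in Section 5, where (\ref{PS}) identifies the limit. The estimates of Section 3 are proved in two appendices.

\section{The density of the top line}

A path is an integer valued function with finitely many unit steps, and its weight is Lebesgue measure on the step positions. The paths from $u$ to $v$ over an interval of length $\ell$ have total weight $I_{v-u}(2\ell)$, a modified Bessel function. By \cite[Theorem 2.1]{PS}, $h(\cdot,t)$ is the top line of the multi-layer PNG model. This is a family of paths $h_0>h_{-1}>\cdots$ with $h_k(\pm t)=k$ and finitely many steps in total, distributed according to the normalized product of the weights.

We use the fermionic description of \cite{PS} in the infinite wedge form of \cite{Ok}. The Fock space $\mathcal F$ has an orthonormal basis indexed by the sets $X\subset\IZ$ which differ from $\{u\le0\}$ in finitely many sites. The vector $|0\rangle$ corresponds to $\{u\le0\}$ itself. Entries of vectors and operators always refer to this basis. The operator $b(u)$ removes the particle at $u$, and gives zero if there is none. The Fermi operator $a(u)$ does the same with the sign $(-1)^{|X\cap(u,\infty)|}$. Set
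\[
\alpha=\sum_u a^*(u+1)a(u),\qquad
\hH=\sum_{u\ge1}(u-\tfrac12)a^*(u)a(u)+\sum_{u\le0}(\tfrac12-u)a(u)a^*(u)\ge0 .
\]
Then $[\alpha^*,\alpha]=1$ and $[\hH,\alpha]=\alpha$. The $(Y,X)$ entry of $e^{\ell(\alpha+\alpha^*)}$ is the weight of the non-touching families leading from $X$ to $Y$ over length $\ell$. The unitary operator $U_R=e^{R(\alpha-\alpha^*)}$ satisfies
\begin{equation}\label{UR}
U_R\,a^*(l)\,U_R^*=\sum_uJ_{u-l}(2R)a^*(u),\qquad U_R|0\rangle=e^{-R^2/2}e^{R\alpha}|0\rangle .
\end{equation}

Following \cite{BO}, define $R(x)$ and $\sigma(x)$ by $t\pm x=Re^{\pm\sigma}$. Fix an integer $1\le L\le2t^{1/6}$ and put $n=2L$, $y_j=j-L$ and $x_j=y_jt^{2/3}$ for $0\le j\le n$. Block $j$ is the interval $[x_{j-1},x_j]$, of length $\ell=t^{2/3}$. Write $R_j=R(x_j)$, $\sigma_j=\sigma(x_j)$, $s_j=\sigma_j-\sigma_{j-1}$ and $\Psi_j=U_{R_j}|0\rangle$. Since $e^{\sigma\hH}U_Re^{-\sigma\hH}=e^{(t+x)\alpha-(t-x)\alpha^*}$, the commutation relations give
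\begin{equation}\label{Pj}
\sP_j:=U_{R_j}e^{-s_j\hH}U_{R_{j-1}}^*=c_j\,e^{-\sigma_j\hH}e^{\ell(\alpha+\alpha^*)}e^{\sigma_{j-1}\hH}
\end{equation}
with a scalar $c_j>0$. The first form shows that $\sP_j$ is a contraction with $\sP_j\Psi_{j-1}=\Psi_j$. The second shows that its entries are nonnegative sums over path families.

In the same way, $e^{(t\pm x_j)(\alpha+\alpha^*)}|0\rangle$ is proportional to $e^{\pm\sigma_j\hH}\Psi_j$. The law of the lines in the window is therefore obtained by resolving $\langle\Psi_n,\sP_n\cdots\sP_1\Psi_0\rangle=1$ into path families. In particular, the configuration at $x_j$ has law $\Psi_j(X)^2$.

Let $\IQ_j^{u,v}$ be the normalized weight on paths from $u$ to $v$ in block $j$, that is, the law of a random walk bridge. For a path $f$ on the window, with $f_j=f(x_j)$, define
\begin{align}
P_j(v,u)&=e^{-\sigma_j(v-1/2)}\,I_{v-u}(2\ell)\,e^{\sigma_{j-1}(u-1/2)},\\
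W_j(v,u)&=P_j(v,u)\,\IQ_j^{u,v}\big(\gamma(x)\ge f(x)\text{ for some $x$ in block $j$}\big).
\end{align}
Let $\sT_j^f$ be obtained from $\sP_j$ by keeping only the families which stay strictly below $f$. If $\chi_z$ projects onto the configurations contained in $(-\infty,z)$, then entrywise
\begin{equation}\label{TP}
0\le\sT^f_j\le\sP_j\chi_{f_{j-1}} .
\end{equation}
Separating the top line from the others gives
\[
P_j(z',z)\int\IQ_j^{z,z'}(df)\,\sT_j^f(Y,X)=\sP_j\big(Y\cup\{z'\},X\cup\{z\}\big)
\]
if $z>\max X$ and $z'>\max Y$. Otherwise the left side vanishes. This has two consequences. First, the operator
\begin{equation}\label{cT}
\mathcal T_j=\sum_{z,z'}P_j(z',z)\int\IQ_j^{z,z'}(df)\;\sT_j^f\otimes|z'\rangle\langle z|
\end{equation}
is a contraction on $\mathcal F\otimes\ell^2(\IZ)$. Second, the law of $h(\cdot,t)$ on the window is
\begin{equation}\label{law}
D(f)\prod_{j=1}^nP_j(f_j,f_{j-1})\,\IQ_j^{f_{j-1},f_j}(df),\qquad
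D(f)=\langle b(f_n)\Psi_n,\sT_n^f\cdots\sT_1^f\,b(f_0)\Psi_0\rangle\le1 .
\end{equation}
The same formula applies to a single block.

To write $D$ through a determinant, we introduce in-points $\bu=(j,u)$ with $0\le j<n$ and out-points $\bv=(k,v)$ with $1\le k\le n$. Block $j$ owns the in-points of time $j-1$ and the out-points of time $j$. Let $W(\bv,\bu)=W_j(v,u)$ if both points belong to block $j$, and $W(\bv,\bu)=0$ otherwise. This kernel is summable, by Lemma \ref{kernel}(b) below. The propagator is
\begin{equation}\label{B}
B(\bu,\bv)=\pm\sum_l e^{(\sigma_k-\sigma_j)(l-1/2)}J_{u-l}(2R_j)J_{v-l}(2R_k).
\end{equation}
Here we take $+\sum_{l\le0}$ if $j<k$ and $-\sum_{l\ge1}$ if $j\ge k$. Since $B$ is bounded, Hadamard's inequality shows that all Fredholm series below converge absolutely. Put
\[
G(\bu_1,\dots,\bu_m;\bv_1,\dots,\bv_m)=\sum_{r\ge0}\frac{(-1)^r}{r!}\sum\prod_{i=m+1}^{m+r}W(\bv_i,\bu_i)\,\det[B(\bu_i,\bv_{i'})]_{i,i'\le m+r},
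\]
where the inner sum is over the points with $i>m$. For any summable kernel $V$ one then has
\begin{equation}\label{exp}
\det(1-B(W+V))=\sum_{m\ge0}\frac{(-1)^m}{m!}\sum\prod_{i=1}^mV(\bv_i,\bu_i)\,G(\bu_1,\dots,\bu_m;\bv_1,\dots,\bv_m).
\end{equation}

\begin{proposition}\label{dens}
Let $\bi=(0,f_0)$ and $\bo=(n,f_n)$, with unit vectors $e_\bi$ and $e_\bo$. Then
\begin{equation}\label{Ddet}
D(f)=G(\bi;\bo)=-\partial_s\det\big(1-B(W+s\,e_\bo e_\bi^T)\big)\big|_{s=0}.
\end{equation}
Moreover,
\begin{equation}\label{Gb}
|G(\bu_1,\dots;\bv_1,\dots)|\le\langle\Psi_n,\mathsf O_n\cdots\mathsf O_1\Psi_0\rangle,\qquad
\mathsf O_j=\prod b^*(v_i)\;\sT_j^f\prod b(u_i),
\end{equation}
where the products in $\mathsf O_j$ run over the points which belong to block $j$.
\end{proposition}

\noindent{\it Proof}: We show that $G$ equals the matrix element in (\ref{Gb}) with $a$ in place of $b$, up to the sign of the time ordering permutation. This implies (\ref{Gb}). It also implies (\ref{Ddet}), because removing the top particle produces no sign.

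Confine the lines to $\{-M,\dots,M\}$, with the particles below frozen. By the Karlin--McGregor formula, $\Psi_0$ and $\Psi_n$ become Slater determinants. Up to a common scalar, $\sP_j$ and $\sT_j^f$ become the exterior powers of the confined versions of $P_j$ and $P_j-W_j$. Expanding the minors of the latter matrix gives
\[
\sT_j^f=\sum_r\frac{(-1)^r}{r!}\sum\prod_{i=1}^rW_j(v_i,u_i)\;a^*(v_1)\cdots a^*(v_r)\,\sP_j\,a(u_r)\cdots a(u_1).
\]
Insert this into the matrix element and apply Wick's theorem, as in \cite[Section 3]{PS}. After division by the confined partition function we obtain the claim, with the confined two-point function in place of $B$.

As $M\to\infty$, the entries of $\Psi_0$, $\Psi_n$, $\sP_j$, $\sT_j^f$ and $W$ increase to their limits. The operators $\sP_j$, $b$ and $b^*$ are contractions with nonnegative entries, so dominated convergence applies to every matrix element. The partition function tends to $1$. The two-point function stays bounded and tends to
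\[
\langle\Psi_k,a^*(v)\sP_k\cdots\sP_{j+1}a(u)\Psi_j\rangle\quad(j<k),\qquad
-\langle\Psi_j,a(u)\sP_j\cdots\sP_{k+1}a^*(v)\Psi_k\rangle\quad(j\ge k).
\]
By (\ref{UR}) and (\ref{Pj}) this is (\ref{B}). Hadamard's inequality justifies the limit in the series for $G$. $\Box$

\section{Edge scaling}

From now on $t$ is large and
\[
\ep=t^{-1/3},\qquad\delta=\ep\log t,\qquad\Lambda=\log t/\sqrt{\log\log t}.
\]
Constants $C$ do not depend on $t$, $L$ or the block. The letter $\tau$ stands for $e^{C\Lambda}$, so that $\tau=t^{o(1)}$. Both may change from line to line. Since $L\le2\ep^{-1/2}$, we have
\begin{equation}\label{frame}
\sigma_j=O(\ep^{1/2}),\qquad R_j=t(1+O(\ep)),\qquad s_j=\ep(1+O(\ep)).
\end{equation}

A site $u$ at time $j$ has the scaled coordinate $\ep(u-2R_j)$. The scaled coordinates of $u,v,z,z'$ are denoted by $\xi,\xi',\zeta,\zeta'$, the time being clear from the context. We write $\xi_-=\max(-\xi,0)$ and $g(u)=e^{-|\xi|/12}$. A path $\gamma$ is scaled to
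\[
\bar\gamma(y)=\ep\big(\gamma(yt^{2/3})-2R(yt^{2/3})\big),
\]
and $\bar h_t$ is the droplet scaled in this way.

The first three lemmas are proved in Appendix A. For $m\ge0$ let
\[
K_m(\xi,\xi')=\int_{-\infty}^0e^{m\lambda}\Ai(\xi-\lambda)\Ai(\xi'-\lambda)\,d\lambda .
\]
For $m<0$, define $K_m$ with $-\int_0^\infty$ in place of $\int_{-\infty}^0$.

\begin{lemma}\label{prop}
For all sites,
\begin{gather}
|\ep^{-1}J_u(2R_j)-\Ai(\xi)|\le C\ep e^{-\xi/24},\label{JAi}\\
\big|\ep^{-1}(B(\bu,\bv)+\delta_{\bu\bv})-K_{k-j}(\xi,\xi')\big|+\ep|\nabla K_{k-j}(\xi,\xi')|\le\frac{C\ep\,e^{-(\xi+\xi')/24}}{1+|j-k|}.\label{BK}
\end{gather}
\end{lemma}

\begin{lemma}\label{kernel}
(a) For fixed $M$ and $|\xi|,|\xi'|\le M\log t$,
\[
P_j(v,u)=\frac{\ep}{\sqrt{4\pi}}\exp\Big(\frac1{12}-\frac{\xi+\xi'}2-\frac{(\xi-\xi')^2}4\Big)\Big(1+O\big(\ep(1+|\xi|+|\xi'|)^3\big)\Big).
\]
(b) For all $u$, $v$ and $f$,
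\[
W_j(v,u)\le C\ep\,e^{2\max\bar f_-}\,g(u)^3g(v)^3,
\]
where the maximum is over block $j$.
\end{lemma}

Let $\beta$ be a Brownian bridge on $[0,1]$ with variance $2$ per unit time, and let $\|\beta\|$ be its supremum norm. Set
\[
\beta^{\xi,\xi'}(y)=(1-y)\xi+y\xi'-y(1-y)+\beta(y).
\]
When comparing with such a process, we identify $[y_{j-1},y_j]$ with $[0,1]$.

\begin{lemma}\label{kmt}
For every $M$ there is $C_M$ with the following property. If $|\xi|,|\xi'|\le M\log t$, then a path $\gamma$ of law $\IQ_j^{u,v}$ can be coupled to $\beta$ so that $\|\bar\gamma-\beta^{\xi,\xi'}\|\le C_M\delta$ with probability at least $1-t^{-M}$.
\end{lemma}

The last lemma is proved in Appendix B. Its first part bounds insertions of the sign-free operators $b$ and $b^*$ near the edge. We use the convention $0^0=1$.

\begin{lemma}\label{fock}
(a) For every $M$, all $p,p'\ge0$, and every $F\in\ell^2(\IZ^{p'}\times\IZ^p)$,
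\[
\Big\|\sum_{\vec u,\vec v}F(\vec v,\vec u)\prod_{i=1}^{p'}g(v_i)b^*(v_i)\;\sP_j\chi_z\prod_{i=1}^pg(u_i)b(u_i)\Big\|\le C_Me^{-M\zeta_-}(Cp)^{p/2}(Cp')^{p'/2}\|F\|_{\ell^2}.
\]
(b) For every $M$, $\IP(|\bar h_t(y_j)|>\Lambda)\le C_Mt^{-M}$.\\
(c) The following vectors have norm at most $C$:
\[
\Omega_j=\sum_ze^{-\zeta_-}\,b(z)\Psi_j\otimes|z\rangle,\qquad
\Omega_j'=\ep^{1/2}\sum_ze^{-|\zeta|/24}\,\Psi_j\otimes|z\rangle .
\]
\end{lemma}

\section{Comparison of the droplets at times $t$ and $t/8$}

\begin{proposition}\label{step}
Let $L$ be an integer with $1\le L\le2(t/8)^{1/6}$. There is a coupling with
\[
\IP\Big(\sup_{|y|\le L}|\bar h_t(y)-\bar h_{t/8}(y)|>C\delta\Big)\le CL\delta .
\]
\end{proposition}

The proof occupies this section. Objects belonging to time $t/8$ are called coarse and carry a superscript $c$. They use the same points $y_j$, and their scaled lattice spacing is $2\ep$.

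\medskip\noindent{\it A common lattice.} For each $j$ choose a two-to-one map $\pi_j$ from fine to coarse sites which changes the scaled coordinate by at most $2\ep$. Let $\iota$ be the isometry $(\iota\phi)(j,u)=2^{-1/2}\phi(j,\pi_ju)$. For a coarse path $f^c$ with $f^c_j=\pi_jf_j$, put
\[
\tP_j=\iota P^c_j\iota^*,\qquad \tW=\iota W^c\iota^*,\qquad\widetilde B=\iota(B^c+\mathbf 1)\iota^*-\mathbf 1 .
\]
Here $\mathbf 1(\bu,\bv)=\delta_{\bu\bv}$, and $W^c$ is formed with $f^c$. Thus $\tP_j(v,u)=\frac12P^c_j(\pi_jv,\pi_{j-1}u)$.

The difference $\widetilde B-\iota B^c\iota^*$ annihilates the range of $\tW$. It also annihilates $e_\bo$, because no in-point has time $n$. Cyclicity of the determinant and (\ref{Ddet}) now give
\begin{equation}\label{Dt}
\widetilde D:=-\partial_s\det\big(1-\widetilde B(\tW+s\,e_\bo e_\bi^T)\big)\big|_{s=0}=\tfrac12D^c(f^c).
\end{equation}

\medskip\noindent{\it Two measures.} For each block $j$ and endpoints $z,z'$, choose a joint law $\widehat\IQ_j^{z,z'}$ of three objects: a fine bridge $f$ from $z$ to $z'$, a coarse bridge $f^c$ from $\pi_{j-1}z$ to $\pi_jz'$, and a Brownian bridge $\beta$. Apply Lemma \ref{kmt} twice and glue the two couplings along $\beta$. In this way we arrange that, for $|\zeta|,|\zeta'|\le\Lambda$,
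\begin{equation}\label{close}
\|\bar f-\beta^{\zeta,\zeta'}\|\le C\delta,\qquad\|\bar f^c-\beta^{\zeta,\zeta'}\|\le C\delta,
\end{equation}
except with probability $t^{-10}$. Call the block \emph{good} if $|\zeta|,|\zeta'|,\|\beta\|\le\Lambda$ and (\ref{close}) holds. Let $\mathcal G$ be the event that all blocks are good. Define
\[
\rho=D\prod_jP_j(f_j,f_{j-1})\,\widehat\IQ_j^{f_{j-1},f_j},\qquad
\tilde\rho=\widetilde D\prod_j\tP_j(f_j,f_{j-1})\,\widehat\IQ_j^{f_{j-1},f_j}.
\]
Under $\rho$, the path $f$ is the droplet at time $t$. Under $\tilde\rho$, the path $f^c$ is the droplet at time $t/8$, since the $2^{n+1}$ choices of $(f_j)$ cancel the $n+1$ factors $\frac12$.

The marginal of $\rho$ in block $j$ is at most $P_j\widehat\IQ_j$, by (\ref{law}). The sum of $P_j(z',z)$ over $|\zeta|,|\zeta'|\le\Lambda$ is at most $\tau/\ep$. Together with Lemma \ref{fock}(b) and the Gaussian tail of $\|\beta\|$, this shows that $\rho(\mathcal G)\ge1-t^{-1}$. It therefore suffices to prove
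\begin{equation}\label{goal}
|\rho-\tilde\rho|(\mathcal G)\le Cn\delta .
\end{equation}
Indeed, under a maximal coupling the two samples then coincide and lie in $\mathcal G$, except with probability $Cn\delta$. The proposition follows from (\ref{close}).

\medskip\noindent{\it Local differences.} In block $j$ set
\[
\Theta_j^0=e^{3\zeta_-+3|\zeta-\zeta'|},\qquad\Theta_j=\Theta_j^0e^{3\|\beta\|},\qquad
\hat p(z',z)=C\ep\,e^{2\zeta_--(\zeta-\zeta')^2/8}.
\]
On a good block $\Theta_j\le\tau$, and Lemma \ref{kernel} gives
\begin{gather}
P_j(z',z)\le\hat p(z',z),\qquad|\tP_j-P_j|(z',z)\le\ep\,\hat p(z',z),\label{phat}\\
W_j(v,u)+\tW_j(v,u)\le C\ep\,\Theta_j\,g(u)^3g(v)^3 .\label{Wb}
\end{gather}
Let $E=\tW-W$. Let $\nu$ be the measure with weights $\nu(u)=\ep g(u)^2$. Its mass is at most $C$.

\begin{lemma}\label{local}
On a good block, $|E_j(v,u)|\le\nu(u)^{1/2}g(u)\,\nu(v)^{1/2}g(v)\,\kappa_j(v,u)$. Here $\kappa_j\ge0$ depends only on the variables of block $j$ and satisfies
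\[
\text{(i) }\ \kappa_j\le\tau,\qquad
\text{(ii) }\ \sum_{u,v}\nu(u)\nu(v)\kappa_j(v,u)\le\tau\delta,\qquad
\text{(iii) }\ \int_{\rm good}\kappa_j\,d\widehat\IQ_j^{z,z'}\le C\delta\,\Theta^0_j .
\]
\end{lemma}

\noindent{\it Proof}: If $|\xi|+|\xi'|>24\log t$, then $g(u)g(v)\le t^{-2}$, and (\ref{Wb}) allows $\kappa_j=\delta$. Assume the contrary and put $w=\xi'-\xi$.

Write $W_j=P_jQ$ and $\tW_j=\tP_j\widetilde Q$, where $Q$ and $\widetilde Q$ are the two hitting probabilities. By Lemma \ref{kernel}(a) and (\ref{Wb}),
\[
|\tP_j-P_j|\,\widetilde Q\le C\ep(1+|\xi|+|\xi'|)^3\,\tW_j\le C\ep^2\,\Theta_j\,g(u)^2g(v)^2 .
\]
Let $\tilde\beta$ be an independent copy of $\beta$. Lemma \ref{kmt} and (\ref{close}) give $|\widetilde Q-Q|\le q+t^{-50}$, where
\[
q=\IP_{\tilde\beta}\big(|\max(\tilde\beta^{\xi,\xi'}-\beta^{\zeta,\zeta'})|\le C\delta\big).
\]
Also $P_j\le C\ep\,g(u)^2g(v)^2e^{2\xi_--w^2/8}$, and $e^{2\xi_-}\le t^{48}$. Hence we may take
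\[
\kappa_j=\delta+C\ep\,\Theta_j+Ce^{2\xi_--w^2/8}\,q .
\]
The first two terms clearly satisfy (i)--(iii). It remains to treat the third.

On the event defining $q$ we have $|\xi-\zeta|\le1+|w|+|\zeta-\zeta'|+\|\beta\|+\|\tilde\beta\|$. Therefore $e^{2\xi_-}\le C\Theta_je^{2|w|+2\|\tilde\beta\|}$ on that event, which proves (i).

For fixed $w$ and $\tilde\beta$, the maximum in the definition of $q$ equals $\xi$ plus a constant. The event thus holds for at most $C\delta/\ep$ sites $u$. Summing first over $u$ and then over $w$ proves (ii).

For (iii) we also average over $\beta$. The process $\tilde\beta^{\xi,\xi'}-\beta^{\zeta,\zeta'}$ is a Brownian bridge of variance $4$ from $\xi-\zeta$ to $\xi'-\zeta'$. Let $k\le|w|+|\zeta-\zeta'|$ be the distance between these endpoints. The maximum exceeds the larger endpoint by at least $r\ge0$ with probability $e^{-r(r+k)/2}$. The corresponding density is at most $C(1+k)e^{-2r}$. If the maximum lies in $[-1,1]$, then $r\ge\xi_--\zeta_--k-1$. The average of $q$ is therefore at most $C\delta\,e^{3k+2\zeta_--2\xi_-}$, which proves (iii). $\Box$

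\medskip\noindent{\it Nonlocal differences.} Let $\Delta=\widetilde B-B$. Applying Lemma \ref{prop} at both times gives
\begin{equation}\label{Delta}
|\Delta(\bu,\bv)|\le\frac{C\ep^2e^{-(\xi+\xi')/24}}{1+|j-k|}.
\end{equation}
On $\mathcal G$ the series $\Delta^\sharp=\Delta+\Delta\tW\Delta+\cdots$ obeys the same bound. Indeed, each further factor $\tW\Delta$ costs at most $\ep\tau$, by (\ref{Wb}) and the inequality
\[
\sum_i\frac1{(1+|j-i|)(1+|i-1-k|)}\le\frac{C\log t}{1+|j-k|}.
\]
Define
\[
V=\tW\Delta^\sharp\tW,\qquad\eta_\bo=\tW\Delta^\sharp e_\bo,\qquad\eta_\bi^T=e_\bi^T\Delta^\sharp\tW,\qquad d=\det(1-\Delta\tW).
\]
Put $\hat g=\nu^{1/2}g$ and $\omega_j=\ep^{1/2}e^{-\bar f(y_j)/24}$. Suppose that $\bu$ belongs to block $j$ and $\bv$ to block $k$. Then (\ref{Wb}) and (\ref{Delta}) yield
\begin{equation}\label{nonloc}
\begin{aligned}
|V(\bv,\bu)|&\le\frac{C\ep}{1+|j-k|}\,\Theta_k\hat g(v)\,\Theta_j\hat g(u),&
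\quad|\Delta^\sharp(\bi,\bo)|&\le C\ep\,\omega_0\,\omega_n,\\
|\eta_\bo(\bv)|&\le\frac{C\ep}{1+n-k}\,\Theta_k\hat g(v)\,\omega_n,&
|\eta_\bi(\bu)|&\le\frac{C\ep}{j}\,\Theta_j\hat g(u)\,\omega_0 .
\end{aligned}
\end{equation}
The same estimates, applied to $\log d=-\sum_m\mathrm{tr}(\Delta\tW)^m/m$, give
\begin{equation}\label{d}
|d-1|\le C\ep\sum_j\Theta_j=o(1).
\end{equation}

For $\tW_s=\tW+s\,e_\bo e_\bi^T$ and small $s$ we have the factorization
\[
\det(1-\widetilde B\tW_s)=\det(1-\Delta\tW_s)\,\det\big(1-B\tW_s(1-\Delta\tW_s)^{-1}\big).
\]
It is elementary for finitely supported kernels and extends by truncation. At $s=0$, the kernel $\tW_s(1-\Delta\tW_s)^{-1}$ equals $W+E+V$, and its derivative is $(e_\bo+\eta_\bo)(e_\bi+\eta_\bi)^T$. Using (\ref{Dt}) and (\ref{exp}), we arrive at
\begin{multline}\label{series}
\frac{\widetilde D}d=\sum_{m\ge0}\frac{(-1)^m}{m!}\sum\prod_{i=1}^m(E+V)(\bv_i,\bu_i)\Big[\Delta^\sharp(\bi,\bo)\,G(\bu_1,\dots;\bv_1,\dots)\\
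+\sum_{\bu_0,\bv_0}(e_\bo+\eta_\bo)(\bv_0)\,(e_\bi+\eta_\bi)(\bu_0)\,G(\bu_0,\bu_1,\dots;\bv_0,\bv_1,\dots)\Big].
\end{multline}

\medskip\noindent{\it Bounds on the individual terms.} Multiply (\ref{series}) by $\prod_j\big(P_j+(\tP_j-P_j)\big)$ and expand. We call the factors $\tP_j-P_j$ and $E_j$ local defects. The four kinds of factor in (\ref{nonloc}) are nonlocal defects. The term without defects is the density of $\rho$. Every other term is specified by the following data:
\begin{itemize}
\item the number $a_j\in\{0,1\}$ of factors $\tP_j-P_j$ and the number $m_j$ of factors $E_j$;
\item the number $r$ of factors $V$, and the blocks in which each of them ends;
\item the choice made in the square bracket, including the blocks in which $\eta_\bo$ and $\eta_\bi$ end.
\end{itemize}
Such a term carries the weight $1/(r!\prod_jm_j!)$. Let $p_j$ and $p_j'$ be the numbers of in-points and out-points which its nonlocal defects place in block $j$.

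Take absolute values, apply (\ref{Gb}), (\ref{phat}), (\ref{nonloc}) and Lemma \ref{local}, and integrate over $\mathcal G$. All these bounds factorize over the blocks. The term is therefore at most its weight, times the numerical prefactors in (\ref{nonloc}), times a matrix element
\[
\langle\Omega_n^\bullet,\mathcal Y_n\cdots\mathcal Y_1\Omega_0^\bullet\rangle
\]
of operators with nonnegative entries on $\mathcal F\otimes\ell^2(\IZ)$. Here $\Omega_0^\bullet=\Omega_0$ if the term contains $e_\bi$, and $\Omega_0^\bullet=\Omega_0'$ otherwise. The same convention applies at time $n$. Passing to these bounded vectors costs factors $\Theta_1^0$ and $\Theta_n^0$, which we put into the end blocks.

If $1<j<n$ and no defect touches block $j$, we may take $\mathcal Y_j=\mathcal T_j$, which is a contraction. In all other blocks we use (\ref{TP}). Dropping the index $j$ from $a,m,p,p'$, we may then take
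\begin{gather*}
\mathcal Y_j=\ep^a\sum_{|\zeta|,|\zeta'|\le\Lambda}\hat p(z',z)\,\Theta_j^0\sum_{\vec u,\vec v}F(\vec v,\vec u)\prod_{i=1}^{m+p'}\hat g(v_i)b^*(v_i)\;\sP_j\chi_z\prod_{i=1}^{m+p}\hat g(u_i)b(u_i)\otimes|z'\rangle\langle z|,\\
F(\vec v,\vec u)=\int_{\rm good}\Theta_j^{\,p+p'}\prod_{i=1}^m\kappa_j(v_i,u_i)\,d\widehat\IQ_j^{z,z'}.
\end{gather*}
Since $\hat g=\nu^{1/2}g$, Lemma \ref{fock}(a) bounds the Fock space operator in terms of the $L^2$ norm of $F$ with respect to the product of the measures $\nu$.

For $m\ge1$, parts (i) and (iii) of Lemma \ref{local} give $\sup F\le\delta\tau^{m+p+p'}$. Part (ii) gives $\|F\|_{L^1}\le\delta^m\tau^{m+p+p'}$. Hence
\[
\|F\|_{L^2}\le\delta_m\tau^{m+p+p'},\qquad\text{where }\delta_0=1\text{ and }\delta_m=\delta^{(m+1)/2}\text{ for }m\ge1 .
\]
Schur's test in the variables $z,z'$ now yields
\begin{equation}\label{crude}
\|\mathcal Y_j\|\le\ep^a\,\delta_m\,\tau^{1+m+p+p'}(m+p)^{(m+p)/2}(m+p')^{(m+p')/2}.
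\end{equation}

For a term with a single defect we can remove the factors $\tau$. In each block of such a term, either $m=0$ and $p+p'\le2$, or $m=1$ and $p=p'=0$. In both cases $\sup F\le C\delta^m(\Theta_j^0)^2$. The kernel $\hat p\,(\Theta^0_j)^3e^{-M\zeta_-}$ has bounded row and column sums for $M=11$. Thus Lemma \ref{fock}(a) gives
\begin{equation}\label{fine}
\|\mathcal Y_j\|\le C\ep^a\delta^m .
\end{equation}

\medskip\noindent{\it Summation.} In a term with a single defect, at most four of the $\mathcal Y_j$ differ from $\mathcal T_j$. By (\ref{fine}) and Lemma \ref{fock}(c), these terms contribute at most
\[
C\Big(n\ep+n\delta+\sum_{j,k}\frac\ep{1+|j-k|}\Big)\le Cn\delta .
\]
The same argument shows $\int_{\mathcal G}\Theta_j\,d\rho\le C$. By (\ref{d}) it follows that $\int_{\mathcal G}|d-1|\,d\rho\le Cn\ep$.

For the remaining terms we use (\ref{crude}). Convexity gives $(m+p)^{m+p}\le(2m)^m(2p)^p$. Both $\sum_jp_j$ and $\sum_jp_j'$ are at most $r+1$. The product over $j$ of the last two factors in (\ref{crude}) is therefore at most
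\[
(2r+2)^{r+1}\prod_j(2m_j)^{m_j}\le C^{r+1}r!\prod_jC^{m_j}m_j! ,
\]
and the factorials cancel the weight of the term. Each defect touches at most two blocks. The prefactors in (\ref{nonloc}) sum to at most $Cn\delta$ for $V$, and to at most $C\delta$ for the other nonlocal defects. Hence the terms are dominated by those in the expansion of
\[
\tau\,(1+\tau\delta)^2\,\sum_{r\ge0}(\tau n\delta)^r\;\prod_{j=1}^n\Big[(1+\tau\ep)\Big(1+\sum_{m\ge1}\tau^m\delta^{(m+1)/2}\Big)\Big].
\]
Since $n\delta\le Ct^{-1/6}\log t$, the terms with at least two defects add up to at most
\[
\tau\big(n\delta^{3/2}+(n\delta)^2\big)=o(n\delta).
\]
Finally, on $\mathcal G$ we have $|\tilde\rho-\rho|\le2|\tilde\rho/d-\rho|+|d-1|\rho$. This proves (\ref{goal}), and with it Proposition \ref{step}. $\Box$

\section{Convergence to the Airy process, optimality}

Taylor expansion of $R$ shows that, for $|y|\le2t^{1/6}$,
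\begin{equation}\label{taylor}
h_t(y)+y^2=\bar h_t(y)-\tfrac14\ep^2y^4+O(\ep).
\end{equation}

\noindent{\it Proof of Theorem \ref{main}}: Round $L$ up to an integer and put $t_k=8^kt$. Proposition \ref{step} couples $\bar h_{t_k}$ to $\bar h_{t_{k+1}}$ on $[-L,L]$. Glue these couplings into one probability space. We have $\sum_kt_k^{-1/3}\log t_k\le C\delta$. By the Borel--Cantelli lemma, $\bar h_{t_k}$ converges uniformly on $[-L,L]$, almost surely. A union bound shows that the limit lies within $C\delta$ of $\bar h_t$, except with probability $CL\delta$.

The limit is continuous, because the jumps of $\bar h_{t_k}$ tend to zero. By (\ref{PS}) and (\ref{taylor}), it has the finite dimensional distributions of $A$. It is therefore the Airy process on $[-L,L]$. Multiplying by $t^{1/3}$ gives the theorem. $\Box$

\medskip\noindent{\it Proof of Theorem \ref{sharp}}: (i) The upper bound follows from Theorem \ref{main} and (\ref{taylor}). For the lower bound we use the Erd\H{o}s--R\'enyi phenomenon \cite{ER}, which also accounts for the optimality of \cite{KMT}.

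Let $\theta>0$ be small and put $\theta'=\theta^2/16$. Take $L=1$ and divide block $1$ into consecutive intervals of length $\theta'\log t$, discarding the remainder. Let $\mathcal E$ be the event that the path rises by less than $\theta\log t$ over each of these intervals.

Consider first the random walk $S$ of (\ref{tilt}), whose jump rates are $1+o(1)$. In a given interval it makes $\lceil\theta\log t\rceil$ up-steps and no down-step with probability at least
\[
t^{-3\theta'-2\theta\log(2\theta/\theta')}.
\]
This exceeds $t^{-1/3}$ if $\theta$ is small enough. By independence, $S$ lies in $\mathcal E$ with probability at most $\exp(-t^{1/4})$.

Now apply (\ref{law}) to block $1$, together with (\ref{tilt}). The probability that the droplet lies in $\mathcal E$ and has scaled endpoints in $[-\Lambda,\Lambda]$ is at most $\tau\ep^{-1}\exp(-t^{1/4})$. In view of Lemma \ref{fock}(b), with probability tending to one $h_t$ rises by at least $\theta\delta$ over some interval of length $r=\theta't^{-2/3}\log t$.

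On the other hand, the increments of $A(y)-y^2$ on a compact interval are absolutely continuous with respect to Brownian motion of variance $2$ \cite[Proposition 4.1]{CH}. By L\'evy's modulus of continuity, with probability tending to one all increments over length $r$ are at most
\[
1.1\sqrt{4r\log(1/r)}\le2\sqrt{\theta'}\,\delta=\theta\delta/2 .
\]
When both events occur, $d_1\ge\theta\delta/4$, whatever the coupling. This also gives the lower bound on $\Pi_L(t)$.

(ii) If $L_t=o(t^{1/6})$, Theorem \ref{main} and (\ref{taylor}) give $d_{L_t}\le C(\delta+\ep^2L_t^4)\to0$ with probability tending to one. Otherwise there are $\theta\in(0,1]$ and a sequence of times along which $y_t=\theta t^{1/6}\le L_t$. By Theorem \ref{main} and (\ref{taylor}), $h_t(y_t)+y_t^2$ converges in law to $A(0)-\theta^4/4$. But $A(y_t)$ has the law of $A(0)$. Their difference therefore cannot tend to zero in probability. $\Box$

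\section{Conclusions}

On a bounded window, the PNG droplet is as close to the Airy process as a random walk is to Brownian motion. The logarithmic error persists up to $|x|=t^{5/6}$. This is the scale at which the parabola in (\ref{PS}) departs from the circular shape by as much as the fluctuations.

Several questions remain open. For growing $L$ we do not claim that the exceptional probability in Theorem \ref{main} is optimal. We have not treated the lower lines or other initial conditions. On the macroscopic scale the amplitude and the time scale of the Airy process must vary with $x$, and it is natural to expect
\[
h(x,t)=2R(x)+R(x)^{1/3}A\Big(\int_0^xt\,R(x')^{-5/3}dx'\Big)+O(\log t)
\]
across the whole droplet. We have not proved this. It involves of order $t^{1/3}$ blocks, so the defects of Section 4 no longer have a small sum, and one would have to exploit cancellations among them.

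\section*{Appendix A: Asymptotics for a single line}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

{\it Proof of Lemma \ref{prop}}: Put $z=\frac1{24}+i\vartheta$. The contour integrals for the two functions read
\begin{equation}\label{contour}
\ep^{-1}J_u(2R_j)=\int_{-\pi/\ep}^{\pi/\ep}e^{2R_j(\sinh\ep z-\ep z)-\xi z}\,\frac{d\vartheta}{2\pi},\qquad
\Ai(\xi)=\int_{-\infty}^{\infty}e^{z^3/3-\xi z}\,\frac{d\vartheta}{2\pi}.
\end{equation}
Both $2R_j(\sinh\ep z-\ep z)$ and $z^3/3$ have real part at most $C-c\vartheta^2$. By (\ref{frame}) they differ by at most $C\ep(|z|^3+|z|^5)$. This proves (\ref{JAi}). The second integral also shows that $\Ai$, $\Ai'$ and $\Ai''$ are bounded by $Ce^{-\xi/24}$, which gives the bound on $\nabla K$.

Let $m=k-j$ and $\lambda_l=\ep(l-\frac12)$. For $m=0$, adding $\delta_{\bu\bv}$ turns $-\sum_{l\ge1}$ into $\sum_{l\le0}$ in (\ref{B}). We pass from the sum to the integral in three steps, and list the errors in units of $e^{-(\xi+\xi')/24}$.

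First replace $\ep^{-1}J_{u-l}(2R_j)$ by $\Ai(\xi-\lambda_l)$, and likewise for $v$. By (\ref{JAi}) this costs $C\ep/(1+|m|)$. Next replace $(\sigma_k-\sigma_j)/\ep=m(1+O(\ep))$ by $m$, at the same cost. What remains is a midpoint Riemann sum for $K_m$. Its error is at most $C\ep^2$ times the $L^1$ norm of the second derivative of the integrand, hence at most $C\ep^2(1+|m|)$. Since $m^2\le16/\ep$, this too is at most $C\ep/(1+|m|)$. $\Box$

\medskip\noindent{\it Proof of Lemma \ref{kernel}}: Let $\bar\sigma=(\sigma_j+\sigma_{j-1})/2$ and $s=s_j$. Let $S$ be the walk started at $0$ with up-rate $e^{-\bar\sigma}$ and down-rate $e^{\bar\sigma}$. Its bridges have the laws $\IQ_j$, and
\[
P_j(v,u)=e^{2\ell\cosh\bar\sigma-s(u+v-1)/2}\,\IP(S_\ell=v-u).
\]
From $x=t\tanh\sigma$ and $R=t/\cosh\sigma$ one computes
\[
2\ell\cosh\bar\sigma-s(R_j+R_{j-1})=\frac{2t\cosh\bar\sigma}{\cosh\sigma_j\cosh\sigma_{j-1}}\Big(\sinh s-s\cosh\frac s2\Big)=\frac1{12}+O(\ep).
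\]
Consequently
\begin{equation}\label{tilt}
P_j(v,u)=\exp\Big(\frac1{12}-\frac s\ep\,\frac{\xi+\xi'}2+O(\ep)\Big)\,\IP(S_\ell=v-u).
\end{equation}
In the same way, $\IE S_\ell=2(R_j-R_{j-1})+O(1)$, and the variance of $S_\ell$ is $\Sigma=2\ep^{-2}(1+O(\ep))$.

The local limit theorem \cite{Ri} states that, at $r$ standard deviations from the mean with $|r|=o(\Sigma^{1/6})$, the point probability of $S_\ell$ is
\[
(2\pi\Sigma)^{-1/2}e^{-r^2/2}\big(1+O((1+|r|^3)\Sigma^{-1/2})\big).
\]
This holds uniformly for bounded $\bar\sigma$, and it gives (a).

For (b), let $\bar S(y)=\ep(S_{y\ell}-\IE S_{y\ell})$ for $0\le y\le1$. This martingale has all exponential moments bounded uniformly in $t$. The largest atom of a Poisson law of mean $\mu$ is $O(\mu^{-1/2})$. Exponential tilting therefore gives $\IP(\bar S(\frac12)=w)\le C\ep e^{-6|w|}$. The Markov property at time $\frac12$, followed by the Cauchy--Schwarz and Doob inequalities, yields
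\[
\IP\Big(\max_{y\le1/2}\bar S(y)\ge r,\ \bar S(1)=w\Big)\le C\ep\,e^{-6|w|-2\max(r,0)}.
\]
Time reversal gives the same bound for the maximum over $y\ge\frac12$, with $r-|w|$ in place of $r$.

The scaled version of $u+S$ is $\xi+\bar S+O(1)$. It can reach $\bar f$ only if $\max\bar S\ge-\xi-\max\bar f_--C$. By (\ref{tilt}) we conclude that
\[
W_j(v,u)\le C\ep\exp\Big(-\frac s\ep\,\xi-2\xi_-+2\max\bar f_--3|\xi-\xi'|\Big).
\]
Since $\frac12\le s/\ep\le\frac32$, this implies (b). $\Box$

\medskip\noindent{\it Proof of Lemma \ref{kmt}}: We use the following theorem of \cite{KMT}. The empirical distribution function $F_N$ of $N$ independent uniform variables can be coupled to a standard Brownian bridge $\beta^\circ$ so that, for all $r\ge0$,
\[
\IP\Big(\sup_y\big|N(F_N(y)-y)-\sqrt N\beta^\circ(y)\big|>C\log N+r\Big)\le Ce^{-cr}.
\]

Choose $\vartheta$ with $2\ell\sinh\vartheta=v-u$. Since $|v-u|\le C\ep^{-3/2}$, we have $\vartheta=O(\ep^{1/2})$. The law $\IQ_j^{u,v}$ is that of the walk with rates $e^{\pm\vartheta}$, conditioned on an event of probability at least $c\ep$. Before conditioning, the numbers $N_\pm$ of up-steps and down-steps are Poisson variables. Hence, except with probability $t^{-M}/3$,
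\[
N_++N_-=2\ep^{-2}\big(1+O(\ep\sqrt{\log t})\big).
\]

Given $N_\pm$, the step positions are independent and uniform. Apply the theorem above to both kinds of step. Except with probability $t^{-M}/3$, the path $\gamma$ minus its chord equals $\sqrt{N_++N_-}\,\beta^\circ+O(\log t)$, with a standard bridge $\beta^\circ$ independent of $N_\pm$. Put $\beta=\sqrt2\,\beta^\circ$. Except with probability $t^{-M}/3$, we have $\|\beta\|\le C_M\sqrt{\log t}$. Finally, $2\ep R$ minus its chord equals $y(1-y)+O(\ep)$ on the block. The errors add up to $O(\delta)$. $\Box$

\section*{Appendix B: Operator bounds in Fock space}
\setcounter{equation}{0}
\renewcommand{\theequation}{B.\arabic{equation}}

{\it Proof of Lemma \ref{fock}}: Let $\Gamma=U_Re^{-s_j\hH/2}$, with $R=R_{j-1}$ or $R=R_j$. For a real $\phi\in\ell^2(\IZ)$, let $\phi_l=\sum_uJ_{u-l}(2R)\phi(u)$ and $a(\phi)=\sum_u\phi(u)a(u)$.

After conjugation by $U_R$, split $a(\phi)$ into its modes $l\le0$ and $l\ge1$. The latter lower $\hH$, and commuting them through $e^{-s_j\hH/2}$ gains the factor $e^{-s_j|l-1/2|/2}$. For $a^*(\phi)$ the two kinds of mode exchange roles. Expanding a product, anticommuting, and using $\|a(\phi)\|=\|\phi\|$, we obtain
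\begin{equation}\label{prod}
\|a(\phi^1)\cdots a(\phi^k)\Gamma\|\le\prod_{i=1}^kc(\phi^i),\qquad
c(\phi)=\Big(\sum_{l\le0}\phi_l^2\Big)^{1/2}+\Big(\sum_{l\ge1}e^{-s_j|l-1/2|}\phi_l^2\Big)^{1/2}.
\end{equation}
The same bound holds for $a^*$, with the two ranges of $l$ interchanged.

\medskip\noindent{\it Number of particles near the edge.} For $\phi$ the unit vector at $u$, (\ref{JAi}) gives $c(\phi)^2\le C\ep e^{-\xi/12}$. This proves part (c). Let $\sN=\sum_ug(u)^2a^*(u)a(u)$. Since $2^x\le1+x$ on $[0,1]$, we have
\[
2^{\sN}\le\prod_u\big(1+g(u)^2a^*(u)a(u)\big).
\]
Expanding this product and using (\ref{prod}) gives
\[
\|\Gamma^*2^{\sN}\Gamma\|\le\exp\Big(C\ep\sum_ug(u)^2e^{-\xi/12}\Big)\le C .
\]
Therefore
\begin{equation}\label{num}
\|(\sN+p)^p\,\Gamma\|\le C(Cp)^p .
\end{equation}

\medskip\noindent{\it Absence of particles near the edge.} Let $\zeta$ be large and negative, and put $k=\lfloor|\zeta|/2\rfloor$. Choose unit vectors $\phi^1,\dots,\phi^k$ by sampling a fixed smooth bump on $k$ disjoint unit intervals of the scaled range $[\zeta,\zeta/2]$. Denote the centers of these intervals by $\xi_i$.

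The function $J_{\cdot-l}(2R)$ is an eigenfunction, with eigenvalue $l$, of
\[
(\mathcal L\phi)(u)=u\phi(u)-R\big(\phi(u+1)+\phi(u-1)\big).
\]
The operator $\ep\mathcal L$ is multiplication by $\xi$ minus $\ep R=O(\ep^{-2})$ times the second difference. Thus $\|(\ep\mathcal L-\xi_i)\phi^i\|\le C$. The component of $\phi^i$ in the modes with $\ep l>\zeta/4$ consequently has norm at most $C/|\zeta|$. The other modes gain at least a factor $e^{-|\zeta|/16}$ in the version of (\ref{prod}) for $a^*$.

Since $\chi_za^*(\phi^i)=0$, the anticommutation relations give $\chi_z=\chi_z\prod_ia(\phi^i)a^*(\phi^i)$. Hence
\begin{equation}\label{hole}
\|\chi_z\Gamma\|\le\|a^*(\phi^1)\cdots a^*(\phi^k)\Gamma\|\le(C/|\zeta|)^{\lfloor|\zeta|/2\rfloor}.
\end{equation}
In particular, $\|\chi_z\Gamma\|\le C_Me^{-M\zeta_-}$ for all $\zeta$ and every $M$.

\medskip\noindent{\it Part (b).} Each $\Psi_j$ has the form $\Gamma|0\rangle$, and $\Lambda\log\Lambda/\log t\to\infty$. The lower tail thus follows from (\ref{hole}). For the upper tail, move the first contour in (\ref{contour}) to real part $\sqrt\Lambda$. This gives $|J_u(2R_j)|\le\exp(\Lambda^{3/2}/2-\xi\sqrt\Lambda)$. The expected number of particles with $\xi>\Lambda$ is then
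\[
\sum_{\xi>\Lambda}\ \sum_{l\le0}J_{u-l}(2R_j)^2\le C\ep^{-2}e^{-\Lambda^{3/2}} .
\]

\medskip\noindent{\it Part (a).} Write $\mathsf b(\vec u)=\prod_{i=1}^pg(u_i)b(u_i)$, and let $\Xi_{\vec u}\in\mathcal F$ for $\vec u\in\IZ^p$. The $X$ entry of $\sum_{\vec u}\mathsf b(\vec u)^*\Xi_{\vec u}$ is the sum of $\prod_ig(u_i)\,\Xi_{\vec u}(X\setminus\vec u)$ over tuples of distinct points of $X$. Apply the Cauchy--Schwarz inequality and use $\sN(X)\le\sN(X\setminus\vec u)+p$. This gives
\[
\Big\|\sum_{\vec u}\mathsf b(\vec u)^*\Xi_{\vec u}\Big\|^2\le\sum_{\vec u}\|(\sN+p)^{p/2}\Xi_{\vec u}\|^2 .
\]
Now replace $\Xi_{\vec u}$ by $\chi_z\Gamma\Xi_{\vec u}$. Since $\sN$ and $\chi_z$ commute,
\[
\|(\sN+p)^{p/2}\chi_z\Gamma\Xi\|^2\le\|(\sN+p)^p\Gamma\Xi\|\,\|\chi_z\Gamma\Xi\| .
\]
By (\ref{num}), (\ref{hole}) and duality, we obtain
\begin{equation}\label{half}
\sum_{\vec u}\|\Gamma^*\chi_z\mathsf b(\vec u)\Phi\|^2\le C_Me^{-2M\zeta_-}(Cp)^p\,\|\Phi\|^2 .
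\end{equation}
Without $\chi_z$, the same bound holds without the exponential factor.

Finally, $\sP_j=\Gamma'\Gamma^*$, where $\Gamma'$ is formed with $R_j$ and $\Gamma$ with $R_{j-1}$. The matrix element of the operator in (a) between $\Phi'$ and $\Phi$ is
\[
\sum_{\vec u,\vec v}F(\vec v,\vec u)\,\big\langle\Gamma'^*\mathsf b(\vec v)\Phi',\,\Gamma^*\chi_z\mathsf b(\vec u)\Phi\big\rangle .
\]
The Cauchy--Schwarz inequality and (\ref{half}) complete the proof. $\Box$

\end{document}
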